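\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\supp}{\mathop{\mathrm{supp}}\nolimits}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Smith theory for Thompson's group $T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a localization theorem, with respect to the Euler class, for actions of certain discrete groups of circle homeomorphisms on finite-dimensional complexes.
As an application, Thompson's group $T$ fixes a point whenever it acts cellularly on a finite-dimensional contractible complex.
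More generally, $T$ obeys the rational Smith theory of the circle group: on finite-dimensional complexes with finite Betti numbers, passing to the fixed point set preserves the Euler characteristic and does not increase the total Betti number.
In contrast, the lift of $T$ to the real line acts on a contractible $3$-dimensional complex without a global fixed point.
\end{abstract}

\section{Introduction}

A \emph{$G$-CW complex} is a CW complex on which a group $G$ acts by permuting cells, so that the stabilizer of a cell fixes it pointwise.
Every simplicial or cubical action is of this kind after barycentric subdivision.
A group $G$ is called a \emph{Smith group} if it has a global fixed point in every finite-dimensional contractible $G$-CW complex.
The name refers to Smith's theorem that finite $p$-groups have this property.
For tori there is a parallel theory with rational coefficients, which follows from Borel's localization theorem (see \cite{AP}).

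Kropholler asked whether a countably infinite Smith group exists.
Arzhantseva, Bridson, Januszkiewicz, Leary, Minasyan and \'Swi\c{a}tkowski \cite{ABJ} constructed infinite finitely generated groups that fix a point in every finite-dimensional mod-$p$ acyclic Hausdorff space, and remarked that they knew no finitely presented example.
Torsion-free Smith groups were found by Fournier-Facio and Sun \cite{FFS}, and Petrosyan \cite{Pet} obtained groups that fix a point in every finite-dimensional complex with finite Betti numbers.
All of these groups are limits of small cancellation quotients, built for the purpose.

We study a classical finitely presented group, Thompson's group $T$.
The known fixed point theorems for $T$ depend on nonpositive curvature.
Farley showed that $T$ has property FA \cite{Far11}, although it acts properly on an infinite-dimensional CAT(0) cube complex \cite{Far05}.
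Kato \cite{Kato} asked whether $T$ and $V$ can act on finite-dimensional CAT(0) complexes without a global fixed point.
She proved that they fix a point in every semi-simple action on a finite-dimensional complete CAT(0) space, and later extended this to the Higman--Thompson groups $T_n$ \cite{Kato2}.
For $V$ and cube complexes, see also \cite{Gen}.

In this article we show that, for cellular actions of $T$, neither curvature nor semi-simplicity is needed.
We first give a general criterion.
An \emph{arc} is a connected open subset of $S^1=\R/\Z$ with two distinct endpoints.
For $G\leq\Homeo^+(S^1)$ and an arc $I$, let $G_I$ be the subgroup of elements that are the identity outside $I$.
Following \cite{BMRT}, we call $G$ \emph{locally moving} if $G_I$ has no fixed point in $I$, for every arc $I$.
Such a group has a smallest nontrivial normal subgroup (Lemma~\ref{local}).
Let $\eu\in H^2(G;\Q)$ be the Euler class of the action on $S^1$.
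For a $G$-CW complex $X$, let $C_*(X)$ be its rational cellular chain complex.
We consider the hypercohomology $H^*(G;C_*(X))$, where $C_q(X)$ is placed in degree $-q$.
It is a module over $H^*(G;\Q)$.

\begin{theorem}\label{criterion}
Let $G\leq\Homeo^+(S^1)$ be locally moving, and let $N$ be its smallest nontrivial normal subgroup.
Suppose that there is a nonempty $G$-invariant set $\Omega\subset S^1$ such that $G_I$ is finitely generated for every arc $I$ with endpoints in $\Omega$.
Then, for every finite-dimensional $G$-CW complex $X$, the inclusion of the fixed point set $X^N$ induces an isomorphism
\[
H^*(G;C_*(X^N))[\eu^{-1}]\;\cong\;H^*(G;C_*(X))[\eu^{-1}].
\]
In particular, if no power of $\eu$ is zero and $X$ is $\Q$-acyclic, then $X^N\neq\emptyset$.
\end{theorem}

No assumption is made on the stabilizers, on the number of orbits of cells, or on local finiteness.
Our main application is the following.
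We write $b_i$ for rational Betti numbers and $\chi$ for the Euler characteristic.

\begin{theorem}\label{smith}
Let $X$ be a finite-dimensional $T$-CW complex with finite Betti numbers. Then
\[
\sum_{j\geq0}b_{i+2j}(X^T)\leq\sum_{j\geq0}b_{i+2j}(X)\quad\text{for all } i\geq 0,
\qquad\text{and}\qquad \chi(X^T)=\chi(X).
\]
\end{theorem}

\begin{corollary}\label{fixed}
Let $X$ be a finite-dimensional $T$-CW complex.
\begin{itemize}
\item[$(1)$] If $X$ is $\Q$-acyclic, then $X^T$ is nonempty and $\Q$-acyclic. In particular, $T$ is a Smith group.
\item[$(2)$] If $X$ has finite Betti numbers and $\chi(X)\neq0$, then $X^T\neq\emptyset$.
\item[$(3)$] If $X$ has the rational homology of $S^m$, then $X^T$ has the rational homology of $S^r$, where $-1\leq r\leq m$ and $m-r$ is even. Here $S^{-1}=\emptyset$.
\end{itemize}
\end{corollary}

Thus there is an infinite simple Smith group of type $F_\infty$.
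The criterion also applies to the Higman--Thompson and Stein groups of the circle (Corollary~\ref{stein}).
Since we only treat cellular actions, our results do not contain those of \cite{Kato} on general CAT(0) spaces.

The next result shows that the Euler class is essential to the fixed point property, and that Corollary~\ref{fixed} is sharp.
Let $\widetilde T\leq\Homeo^+(\R)$ be the group of all lifts of elements of $T$.
It is a central extension of $T$ by $\Z$.

\begin{proposition}\label{sharp}
The group $\widetilde T$ acts without a global fixed point on a contractible $3$-dimensional simplicial complex.
The group $T$ acts without a global fixed point on a $3$-dimensional complex homotopy equivalent to $S^1$.
Every pair $(m,r)$ allowed by Corollary~\ref{fixed}~$(3)$ occurs.
\end{proposition}

To prove Theorem~\ref{criterion}, we attach to each subgroup $H$ a singular set $\Sigma(H)\subset S^1$, which is empty only if $H$ contains $N$.
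We then compute $H^j(G;\Q[G/H])$ using all finite divisions of the circle.
Where the singular set is spread over more than $3j$ arcs of a division, commuting subgroups force the cohomology to vanish.
Where it occupies exactly $k\leq 3j$ arcs, counting these arcs gives a primitive of the Euler cocycle.

Several ingredients have precedents.
Commuting subgroups with disjoint supports are the main tool of \cite{Kato}.
The vanishing of group cohomology as an obstruction to actions on finite-dimensional complexes goes back to Brown--Geoghegan \cite{BG} and Kropholler \cite{Kro}, and was recently applied to lattices in \cite{BBBS}.
The commutator argument in Lemma~\ref{product} is familiar from the study of subdirect products \cite{BHMS}.
Theorem~\ref{smith} is deduced from localization just as in the case of tori.

\section{Permutation modules and a fixed point criterion}

In this section we collect facts on locally moving groups and on the cohomology of direct products, and then prove Theorem~\ref{criterion}.
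All modules are vector spaces over $\Q$.
We use freely the following consequence of the Hochschild--Serre spectral sequence: if $K$ is normal in $\Gamma$ and $H^i(K;M)=0$ for $i\leq j$, then $H^i(\Gamma;M)=0$ for $i\leq j$.

\subsection{Singular sets}

Let $G$ be locally moving.
For an arc $I$, let $G_I^c$ be the group of elements supported in a compact subset of $I$, and let $R_I=[G_I^c,G_I^c]$.
Then $R_J\leq R_I$ if $J\subset I$, and $gR_Ig^{-1}=R_{gI}$ for $g\in G$.
Let $N$ be the normal subgroup of $G$ generated by all the $R_I$.
The \emph{singular set} of a subgroup $H\leq G$ is
\[
\Sigma(H)=\{x\in S^1\mid R_I\not\leq H\text{ for every arc $I$ containing $x$}\}.
\]
It is closed, and $\Sigma(gHg^{-1})=g\Sigma(H)$.
The arguments in the next lemma are standard (cf.\ \cite{BMRT}).

\begin{lemma}\label{local}
Let $I$ be an arc.
\begin{itemize}
\item[$(1)$] For every compact interval $J\subset I$ and every arc $U\subset I$, there is $g\in R_I$ with $gJ\subset U$.
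\item[$(2)$] $R_I$ is perfect and lies in every finite-index subgroup of $G_I$.
\item[$(3)$] If $\Sigma(H)=\emptyset$, then $N\leq H$.
\item[$(4)$] $N$ is the smallest nontrivial normal subgroup of $G$.
\end{itemize}
\end{lemma}

\begin{proof}
$(1)$ For every arc $I'$, each $G_{I'}$-orbit in $I'$ accumulates at both ends of $I'$, since its supremum and infimum are fixed.
Write $J=[a,b]$ and $U=(u,u')$, where we may assume $u\in I$.
Choose $g_1\in G_I^c$ with $g_1a>u$, then $y\in I$ with $y>g_1b$, and then $g_2\in G_{(u,y)}$ with $g_2g_1b<u'$.
The element $g=g_2g_1\in G_I^c$ maps $J$ into $U$.
By what we have just shown, some $h\in G_I^c$ moves $\supp(g)$ off $J$.
Then $ghg^{-1}h^{-1}\in R_I$ agrees with $g$ on $J$.

$(2)$ If $a,b$ are supported in a set $J$ and $fJ\cap J=\emptyset$, then
\begin{equation}\label{higman}
[a,b]=[[a,f],b].
\end{equation}
Let $L$ be a nontrivial normal subgroup of $G_I$.
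Some element of $L$ moves an arc off itself, so by $(1)$ every compact interval in $I$ is moved off itself by an element of $L$.
Hence $R_I\leq L$ by \eqref{higman}.
As $G_I$ is infinite, this applies to the normal core of any finite-index subgroup.
It also applies to $[R_I,R_I]$, because $R_I$ is nonabelian: by $(1)$ it is nontrivial, and it moves the support of any of its elements off itself.

$(3)$ Call an arc $I$ \emph{good} if $R_I\leq H$.
Good arcs cover $S^1$, and subarcs and $H$-translates of good arcs are good.
Let $[a,b]$ be a compact interval in $S^1$, and let $y$ be the supremum of the $z\in(a,b]$ such that $[a,z]$ lies in a good arc.
Take a small good arc $I$ around $y$ with $a\notin I$, and points $z<y<z'$ in $I$.
By $(1)$, an element of $R_I\leq H$ maps $[a,z']$ into $[a,z]$.
So $[a,z']$ lies in a good arc.
It follows that $y=b$ and that $[a,b]$ lies in a good arc.
For any arc $I'$, two elements of $G_{I'}^c$ are supported in a common compact interval, so their commutator is in $H$.

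$(4)$ Let $L$ be a nontrivial normal subgroup of $G$.
By \eqref{higman}, $L$ contains $R_U$ for some arc $U$.
So $\Sigma(L)$ is a proper closed $G$-invariant set.
By $(1)$ all $G$-orbits are dense, so $\Sigma(L)=\emptyset$, and $(3)$ applies.
\end{proof}

\subsection{Vanishing for direct products}

\begin{lemma}\label{depth}
Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_r$, where each $\Gamma_i$ is finitely generated.
Let $Y_i$ be a $\Gamma_i$-set without finite orbits, and let $Y=Y_1\times\cdots\times Y_r$.
Let $M=\bigoplus_{y\in Y}M_y$ be a $\Gamma$-module with $gM_y=M_{gy}$ for all $g$ and $y$.
Then $H^j(\Gamma;M)=0$ for $j<r$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial.
Let $\Gamma'=\Gamma_2\times\cdots\times\Gamma_r$ and $Y'=Y_2\times\cdots\times Y_r$.
Call a $\Gamma'$-module \emph{deep} if its cohomology vanishes in degrees less than $r-1$.
Products and extensions of deep modules are deep.
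By induction, a $\Gamma'$-module graded by $Y'$ as in the statement is deep. In particular $M$ is deep.

Let $B^t=\mathrm{Map}(\Gamma_1^t,M)$ be the inhomogeneous cochain complex of $\Gamma_1$.
Its terms are products of copies of $M$ as $\Gamma'$-modules, so they are deep, and $H^*(\Gamma;M)=H^*(\Gamma';B^*)$.
Let $F$ be a finite generating set of $\Gamma_1$, and define $\delta_F\colon M\to M^F$ by $\delta_F(m)=(gm-m)_{g\in F}$.
This map is injective, because elements of $M$ have finite support in $Y$ and $Y_1$ has no finite orbit.
Since $F$ is finite, $M^F$ is graded by $Y'$.
The map $\delta_F$ preserves this grading, so its cokernel is deep.
Restricting cochains to $F$ gives an exact sequence
\[
0\to\prod_{g\in\Gamma_1\setminus F}M\to B^1/\delta B^0\to M^F/\delta_FM\to0 .
\]
Thus $B^1/\delta B^0$ is deep.
As $\delta\colon B^0\to B^1$ is injective, $B^*$ is quasi-isomorphic to the complex $B^1/\delta B^0\to B^2\to\cdots$.
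This complex starts in degree $1$ and has deep terms, so its hypercohomology vanishes in degrees less than $r$.
\end{proof}

The stabilizers that we meet need not lie in a product of small subgroups. For example, they may be diagonal. The next lemma deals with this.

\begin{lemma}\label{product}
Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_m$, where $m\geq2$ and each $\Gamma_i$ is finitely generated.
Let $R_i\leq\Gamma_i$ be a perfect subgroup contained in every finite-index subgroup of $\Gamma_i$.
Let $S$ be a $\Gamma$-set such that, for every $s\in S$, more than $3d$ of the groups $R_i$ do not fix $s$.
Then $H^j(\Gamma;\Q[S])=0$ for $j\leq d$.
\end{lemma}

\begin{proof}
Fix $s\in S$ with stabilizer $H$, and let $E=\{i\mid R_i\not\leq H\}$.
We claim that for each $i\in E$ there is $\phi(i)\neq i$ such that $\pr_i(H\cap\ker\pr_{\phi(i)})$ has infinite index in $\Gamma_i$.
Suppose not.
Then for every $l\neq i$ and every $g\in R_i$, there is an element of $H$ with $i$-th coordinate $g$ and $l$-th coordinate $1$.
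An iterated commutator of $m-1$ such elements, one for each $l\neq i$, lies in $\Gamma_i$.
Therefore $H$ contains the $(m-1)$-st term of the lower central series of $R_i$, which is $R_i$.
This contradiction proves the claim.

Join $i$ to $\phi(i)$ whenever both are in $E$.
Every subgraph of the resulting graph has at most as many edges as vertices, and hence has a vertex of degree at most $2$.
So the graph is $3$-colourable.
Since $|E|>3d$, there is $B\subset E$ with $|B|=d+1$ and $\phi(B)\cap B=\emptyset$.
Writing $\Gamma_B=\prod_{i\in B}\Gamma_i$, we obtain
\begin{equation}\label{small}
[\Gamma_i:\pr_i(H\cap\Gamma_B)]=\infty\quad\text{for all }i\in B.
\end{equation}
Condition \eqref{small} is invariant under conjugation of $H$.
Hence $S$ is a finite disjoint union of $\Gamma$-sets $S_B$, with $|B|=d+1$, such that all stabilizers in $S_B$ satisfy \eqref{small}.

For $i\in B$, let $Y_i$ be the set of $\Gamma_{B\setminus\{i\}}$-orbits in $S_B$.
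The stabilizer in $\Gamma_i$ of the orbit of $s$ is $\pr_i(H\cap\Gamma_B)$, so $Y_i$ has no finite $\Gamma_i$-orbit.
The natural map $S_B\to\prod_{i\in B}Y_i$ is $\Gamma_B$-equivariant and gives a grading of $\Q[S_B]$.
By Lemma~\ref{depth}, $H^j(\Gamma_B;\Q[S_B])=0$ for $j\leq d$.
As $\Gamma_B$ is normal in $\Gamma$, the same holds for $\Gamma$.
\end{proof}

\subsection{The Euler class on permutation modules}

For $x,y,z\in S^1$, let $c(x,y,z)=1$ if $z$ lies in the positively oriented interval $[x,y)$, and $c(x,y,z)=0$ otherwise. Here $[x,x)=\emptyset$.
The function $c$ is invariant under $\Homeo^+(S^1)$.
In terms of fractional parts, $c(x,y,z)=\{y-x\}+\{z-y\}-\{z-x\}$, and therefore
\begin{equation}\label{cocycle}
c(x_1,x_2,y)-c(x_0,x_2,y)+c(x_0,x_1,y)=c(x_0,x_1,x_2).
\end{equation}
The Euler class is represented by the homogeneous cocycle $(g_0,g_1,g_2)\mapsto c(g_0x,g_1x,g_2x)$, for any $x\in S^1$.

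\begin{proposition}\label{key}
Let $G$, $N$ and $\Omega$ be as in Theorem~\ref{criterion}, and let $S$ be a $G$-set in which $N$ fixes no point. Then
\[
\eu^{3j+1}\cdot H^j(G;\Q[S])=0\quad\text{for every }j\geq0.
\]
\end{proposition}

\begin{proof}
Let $M=\Q[S]$, and write $m_s$ for the coefficient of $s$ in $m\in M$.
Let $\Sigma(s)$ be the singular set of the stabilizer of $s$.
It is nonempty by Lemma~\ref{local}~$(3)$.
Splitting $S$ into two invariant subsets, we may assume that the sets $\Sigma(s)$ are all finite or all infinite.

\medskip\noindent\emph{Step 1: a resolution.}
A \emph{division} is a pair $v=(D,x)$, where $D\subset\Omega$ is finite, $|D|\geq2$ and $x\in D$.
The \emph{arcs of $v$} are the components of $S^1\setminus D$.
Write $(D,x)\leq(D',x')$ if $D\subset D'$.
This is a $G$-invariant directed preorder.
Let $\D_p$ be the set of chains $v_0\leq\cdots\leq v_p$, repetitions allowed, and write $v_i=(D_i,x_i)$.
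Since the preorder is directed, the chain complex $\Q[\D_*]$ is a resolution of $\Q$.
Hence the cochain complex $A^p=\mathrm{Map}(\D_p,M)$, with the conjugation action of $G$, is a resolution of $M$, and
\[
H^*(G;M)=H^*(G;A^*).
\]

The function $e(v_0,v_1,v_2)=c(x_0,x_1,x_2)$ is an invariant cocycle on $\D_*$, and it represents $\eu$.
Indeed, take an equivariant chain map over $\Q$ from the bar resolution to $\Q[\D_*]$, and compose it with the map to the acyclic complex $\Q[(S^1)^{*+1}]$ given by $(D,x)\mapsto x$.
The composite is equivariantly homotopic to an orbit map.
It follows that multiplication by $\eu$ is induced by the equivariant cochain map $\epsilon\colon A^*\to A^{*+2}$,
\[
(\epsilon f)(v_0,\dots,v_{p+2})=e(v_0,v_1,v_2)\,f(v_2,\dots,v_{p+2}).
\]

Any $G$-invariant function $b\colon\D_1\times S\to\Q$ defines an equivariant map $h\colon A^*\to A^{*+1}$ by
\[
(hf)(v_0,\dots,v_{p+1})_s=b(v_0,v_1;s)\,f(v_1,\dots,v_{p+1})_s .
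\]
Put $\delta b(v_0,v_1,v_2;s)=b(v_1,v_2;s)-b(v_0,v_2;s)+b(v_0,v_1;s)$.
The Leibniz rule gives
\begin{equation}\label{homotopy}
((\delta h+h\delta)f)(v_0,\dots,v_{p+2})_s=\delta b(v_0,v_1,v_2;s)\,f(v_2,\dots,v_{p+2})_s .
\end{equation}

\medskip\noindent\emph{Step 2: finite singular sets.}
If all $\Sigma(s)$ are finite, take
\[
b(v_0,v_1;s)=\frac1{|\Sigma(s)|}\sum_{y\in\Sigma(s)}c(x_0,x_1,y).
\]
Then $\delta b=e$ by \eqref{cocycle}, so $\epsilon=\delta h+h\delta$, and $\eu$ acts as zero on $H^*(G;M)$.
From now on we assume that all $\Sigma(s)$ are infinite.

\medskip\noindent\emph{Step 3: a filtration.}
Call an arc of $v$ \emph{$s$-active} if it contains infinitely many points of $\Sigma(s)$.
Let $a(v,s)\geq1$ be the number of $s$-active arcs of $v$. The function $a$ is $G$-invariant.
If $v\leq w$, inclusion defines a surjection from the $s$-active arcs of $w$ to those of $v$.
So $a(v,s)\leq a(w,s)$, and in the case of equality this surjection is a bijection.
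Define
\[
A_k^p=\{f\in A^p\mid f(v_0,\dots,v_p)_s=0\text{ whenever }a(v_0,s)>k\}.
\]
Since $a$ is monotone, $A_k^*$ is a $G$-invariant subcomplex, preserved by $\epsilon$ and by every map $h$ as in Step~1.
We have $0=A_0^*\subset A_1^*\subset\cdots$.

\medskip\noindent\emph{Step 4: the map $H^j(G;A_{3j}^*)\to H^j(G;A^*)$ is surjective.}
For $\tau=(v_0,\dots,v_p)\in\D_p$, let $G_\tau$ be its stabilizer and let $S_\tau=\{s\in S\mid a(v_0,s)>3j\}$.
Then $A^p/A_{3j}^p=\prod_{\tau\in\D_p}\Q[S_\tau]$.
By Shapiro's lemma,
\[
H^i(G;A^p/A^p_{3j})=\prod_{\tau\in G\backslash\D_p}H^i(G_\tau;\Q[S_\tau]).
\]
The group $G_\tau$ is the pointwise stabilizer of $D_p$, because it preserves the cyclic order of $D_p$ and fixes $x_p$.
It has the normal subgroup $\Gamma=\prod_IG_I$, where $I$ runs over the arcs of $v_p$.
Each factor is finitely generated by hypothesis.
If $s\in S_\tau$, then more than $3j$ of these arcs $I$ meet $\Sigma(s)$, and for each of them $R_I$ does not fix $s$.
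By Lemma~\ref{local}~$(2)$ and Lemma~\ref{product}, $H^i(\Gamma;\Q[S_\tau])=0$ for $i\leq j$.
Hence $H^i(G_\tau;\Q[S_\tau])=0$ for $i\leq j$.

So $H^i(G;A^p/A^p_{3j})=0$ for all $i\leq j$ and all $p\geq0$.
The hypercohomology spectral sequence gives $H^j(G;A^*/A_{3j}^*)=0$, and the assertion follows.

\medskip\noindent\emph{Step 5: $\epsilon$ is equivariantly null-homotopic on $A_k^*/A_{k-1}^*$ for $k\geq1$.}
Let $b(v_0,v_1;s)$ be the number of $s$-active arcs of $v_1$ contained in $[x_0,x_1)$.
This function is $G$-invariant. We claim that
\begin{equation}\label{primitive}
\delta b(v_0,v_1,v_2;s)=k\,e(v_0,v_1,v_2)\quad\text{if }a(v_0,s)=a(v_2,s)=k.
\end{equation}
Choose points $y_1,\dots,y_k$, one in each $s$-active arc of $v_2$.
Since $a(v_1,s)=k$, there is also exactly one of them in each $s$-active arc of $v_1$.
For $0\leq\alpha<\beta\leq2$, both $x_\alpha$ and $x_\beta$ belong to $D_\beta$, so each arc of $v_\beta$ is either contained in $[x_\alpha,x_\beta)$ or disjoint from it. Thus
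\[
b(v_\alpha,v_\beta;s)=\sum_{l=1}^kc(x_\alpha,x_\beta,y_l),
\]
and \eqref{primitive} follows from \eqref{cocycle}.

Now let $f\in A_k^p$ and $f'=(\delta h+h\delta-k\epsilon)f$.
Suppose that $a(v_0,s)\geq k$.
If $a(v_2,s)>k$, then $f(v_2,\dots,v_{p+2})_s=0$.
Otherwise $a(v_0,s)=a(v_2,s)=k$, and \eqref{primitive} applies.
In both cases $f'(v_0,\dots,v_{p+2})_s=0$ by \eqref{homotopy}.
Hence $f'\in A_{k-1}^{p+2}$, and $h/k$ is the required homotopy.

\medskip
By Step~5, $\epsilon$ maps $H^*(G;A_k^*)$ into the image of $H^*(G;A_{k-1}^*)$.
Therefore $\epsilon^{3j}$ is zero on $H^*(G;A_{3j}^*)$.
By Step~4, $\eu^{3j}$ annihilates $H^j(G;M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
The set $X^N$ is a $G$-invariant subcomplex.
We have $C_q(X,X^N)\cong\Q[S_q]$, where $S_q$ is the set of $q$-cells not fixed by $N$.
By Proposition~\ref{key}, $H^*(G;\Q[S_q])[\eu^{-1}]=0$ for every $q$.
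Localization is exact, and $C_*(X,X^N)$ has only finitely many nonzero terms.
Induction on their number gives $H^*(G;C_*(X,X^N))[\eu^{-1}]=0$.
The long exact sequence of the pair yields the isomorphism.

If $X$ is $\Q$-acyclic, then $H^*(G;C_*(X))=H^*(G;\Q)$.
If moreover $X^N=\emptyset$, then $H^*(G;\Q)[\eu^{-1}]=0$, which means that a power of $\eu$ is zero.
\end{proof}

\section{Applications to Thompson-type groups}

\subsection{Thompson's group $T$}

Thompson's group $T$ consists of the orientation-preserving piecewise linear homeomorphisms of $\R/\Z$ that preserve the set $\Omega=\Z[1/2]/\Z$, have finitely many breakpoints, all in $\Omega$, and have slopes that are powers of $2$.
We use the following facts.
\begin{itemize}
\item[(a)] $T$ is infinite, simple and finitely presented. If $I$ has endpoints in $\Omega$, then $T_I$ is isomorphic to Thompson's group $F$, which is finitely generated, and $T_I$ has no fixed point in $I$ \cite{CFP}.
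\item[(b)] $T$ is of type $FP_\infty$ \cite{Brown}.
\item[(c)] $H^*(T;\Q)=\Q[\alpha,\eu]/(\alpha\cdot\eu)$, where $\alpha$ is the discrete Godbillon--Vey class, of degree $2$ \cite{GS}.
\end{itemize}
By (a), Theorem~\ref{criterion} applies with $G=N=T$.

\begin{proof}[Proof of Theorem~\ref{smith}]
For a bounded chain complex $C$ of $\Q T$-modules, let $L^*(C)=H^*(T;C)[\eu^{-1}]$.
It is a $2$-periodic graded vector space.
By (c), $H^*(T;\Q)[\eu^{-1}]=\Q[\eu^{\pm1}]$.
By (b), $H^*(T;W)=H^*(T;\Q)\otimes W$ for every trivial module $W$.
So a trivial module $W$, placed in degree $q$, has $L^i(W)=W$ for $i\equiv q \pmod 2$ and $L^i(W)=0$ otherwise.
A complex $C$ of trivial modules is the sum of its homology and a contractible complex, so
\begin{equation}\label{trivial}
L^i(C)\cong\bigoplus_{q\equiv i\ (2)}H_q(C),
\end{equation}
naturally for maps between such complexes.

Next let $C$ be any bounded complex with finite-dimensional homology.
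Finitely generated linear groups are residually finite by Malcev's theorem, so (a) shows that $T$ acts trivially on $H_*(C)$.
Let $\tau_iC\subset C$ be the subcomplex consisting of the chains of degree greater than $i$ and the cycles of degree $i$.
The quotient $\tau_iC/\tau_{i+1}C$ is quasi-isomorphic to $H_i(C)$ placed in degree $i$.
The $2$-periodic long exact sequences of this filtration give
\begin{equation}\label{count}
\dim L^i(C)\leq\sum_{q\equiv i\ (2)}\dim H_q(C),\qquad \dim L^0(C)-\dim L^1(C)=\chi(C).
\end{equation}

By Theorem~\ref{criterion}, $L^*(C_*(X^T))\cong L^*(C_*(X))$.
Together with \eqref{trivial} and \eqref{count}, this shows that $X^T$ has finite Betti numbers and that $\chi(X^T)=\chi(X)$.
By \eqref{trivial}, the map
\[
L^i(\tau_iC_*(X^T))\to L^i(C_*(X^T))\cong L^i(C_*(X))
\]
is injective, and its domain has dimension $\sum_{j\geq0}b_{i+2j}(X^T)$.
It factors through $L^i(\tau_iC_*(X))$, which has dimension at most $\sum_{j\geq0}b_{i+2j}(X)$ by \eqref{count}.
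\end{proof}

\begin{proof}[Proof of Corollary~\ref{fixed}]
Part $(2)$ follows from $\chi(X^T)=\chi(X)$.
In $(1)$, the set $X^T$ is nonempty by $(2)$ and has total Betti number at most $1$.
In $(3)$, it has total Betti number at most $2$, no homology above degree $m$, and the Euler characteristic of $S^m$.
These conditions leave only the stated possibilities.
\end{proof}

\subsection{Higman--Thompson and Stein groups}

Let $n_1,\dots,n_k\geq2$ be multiplicatively independent integers.
The \emph{Stein group} $T_{n_1,\dots,n_k}$ is defined in the same way as $T$, with $\Omega=\Z[1/(n_1\cdots n_k)]/\Z$ and with slopes in the multiplicative group $\langle n_1,\dots,n_k\rangle$.
For $k=1$ we obtain the \emph{Higman--Thompson group} $T_n$.

\begin{lemma}\label{nonzero}
Let $G\leq\Homeo^+(S^1)$ be of type $FP_\infty$ and contain rotations of arbitrarily large finite order.
Then no power of $\eu\in H^2(G;\Q)$ is zero.
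\end{lemma}

\begin{proof}
The $l$-th power of the integral Euler class restricts to a generator of $H^{2l}(\Z/m;\Z)\cong\Z/m$ on a rotation subgroup of order $m$.
As $m$ is unbounded, this power has infinite order.
Since $G$ is of type $FP_\infty$, we have $H^{2l}(G;\Q)=H^{2l}(G;\Z)\otimes\Q$.
\end{proof}

\begin{corollary}\label{stein}
Let $G=T_{n_1,\dots,n_k}$.
The smallest nontrivial normal subgroup of $G$ fixes a point in every finite-dimensional $\Q$-acyclic $G$-CW complex.
\end{corollary}

\begin{proof}
The group $G$ is locally moving.
For arcs $I$ with endpoints in $\Omega$, the groups $G_I$ are finitely generated, by \cite{Brown} for $k=1$ and by \cite{Stein} in general.
The subgroup $T_{n_1}\leq G$ is of type $FP_\infty$ \cite{Brown} and contains rotations of order $n_1^t$ for all $t$.
By Lemma~\ref{nonzero}, no power of $\eu$ vanishes on it.
Now apply Theorem~\ref{criterion}.
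\end{proof}

\begin{remark}\rm
It matters that Theorem~\ref{criterion} uses chains on $X$ rather than cochains.
The corresponding statement for Borel cohomology $H^*(G;C^*(X))$ is false.
Let $H<T$ be the centralizer of the rotation of order $2$.
It is an extension of $T$ by $\Z/2$, so Lemma~\ref{nonzero} applies to it.
The discrete space $X=T/H$ has no fixed point, but its Borel cohomology $H^*(H;\Q)$ does not vanish after inverting $\eu$.
\end{remark}

\subsection{Actions without fixed points}

The following complex was suggested by the description of the classifying space of the dyadic pseudogroup as a $3$-sphere \cite{GS}.
Its halving moves are those of the complexes in \cite{Stein,Far05}.

\begin{proof}[Proof of Proposition~\ref{sharp}]
Consider the increasing piecewise linear maps $f\colon[0,1]\to\R$ with $f(0)$ dyadic, finitely many breakpoints, all dyadic, and slopes that are powers of $2$.
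The \emph{length} of $f$ is $f(1)-f(0)$.
Its \emph{halves} are $f_0(t)=f(t/2)$ and $f_1(t)=f((t+1)/2)$.
Form a graph with these maps as vertices, by joining $f$ to $f_0$ and $f_1$, and joining $f$ to $f'$ whenever $f(1)=f'(0)$.
Let $Y$ be its flag complex.
The group $\widetilde T$ acts on $Y$ by composition.

Let $Y'$ be a full subcomplex that contains $f$, $f_0$, $f_1$ and no vertex longer than $f$.
Let $P$ be the full subcomplex of $Y'$ on the vertices $f'$ with $f'(1)=f(0)$, and let $P'$ be the one on the vertices with $f'(0)=f(1)$.
Adjacent vertices have intersecting images.
So the link of $f$ in $Y'$ consists of the cones $f_0*P$ and $f_1*P'$, joined by the edge $f_0f_1$.
In particular, this link is contractible.
Every edge of $P$ joins a vertex to its right half, so $P$ contains no triangle, and similarly for $P'$.
Taking $f$ to be a longest vertex of a given simplex, we see that simplices of $Y$ have at most four vertices.
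This bound is attained, so $\dim Y=3$.

Say that the maps $t\mapsto(t+i)/2^n$, for $i\in\Z$, have \emph{level} $n$.
Take any finite set of vertices.
If $n$ is large, each of them can be halved repeatedly until all the resulting maps have level $n$.
Let $W$ be the finite set of maps that occur in this process, together with enough maps of level $n$ to make those of level $n$ consecutive.
Each $f\in W$ that is not of level $n$ is longer than $2^{-n}$ and has both halves in $W$.
Delete these vertices from the full subcomplex on $W$, in order of decreasing length.
Each has a contractible link when it is deleted, so the homotopy type does not change, and what remains is a path.
Thus every finite subcomplex of $Y$ lies in a contractible one, and $Y$ is contractible.

Suppose that $g\in\widetilde T$ stabilizes a simplex.
Then a positive power of $g$ is the identity on the image of each of its vertices.
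As $g$ is increasing, the same is true of $g$ itself.
It follows that $Y$ is a $\widetilde T$-CW complex without a global fixed point, on which the central subgroup $\Z$ acts freely.
Hence $Y/\Z$ is a $3$-dimensional $T$-CW complex homotopy equivalent to $S^1$.
Each stabilizer of a point of $Y/\Z$ is the image of a stabilizer in $Y$, and so is the identity on an arc of the circle.
Therefore $T$ has no fixed point in $Y/\Z$.

Finally, take the join of $(m-r)/2$ copies of $Y/\Z$ with a sphere $S^r$ on which $T$ acts trivially.
This complex is homotopy equivalent to $S^m$, and its fixed point set is $S^r$.
\end{proof}

\end{document}
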